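\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Definition}{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\def\HH{{\mathbf H}^3}
\def\CC{{\mathbf C}}
\def\QQ{{\mathbf Q}}
\def\ZZ{{\mathbf Z}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\V{{\mathcal V}}
\def\OO{{\mathcal O}}
\def\PSL{\operatorname{PSL}_2}
\def\vol{\operatorname{vol}}

\begin{document}

\title{Algebraic traces and closed hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a convex cocompact hyperbolic $3$-manifold covers a closed one if and only if the traces of its holonomy are algebraic. This determines which closed hyperbolic surfaces are totally geodesic in a closed hyperbolic $3$-manifold.
\end{abstract}

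\section{Introduction}

Two restrictions are known on a finitely generated subgroup of the fundamental group of a closed hyperbolic $3$-manifold. By tameness \cite{A1,CG} and the covering theorem \cite{Ca}, it is either a virtual fibre or convex cocompact. By rigidity, its traces are algebraic numbers \cite[Theorem 3.1.2]{MR}. (All manifolds in this paper are orientable.)

\begin{Definition}
A hyperbolic manifold $N=\HH/\Lambda$ is \emph{algebraic} if every element of $\Lambda\subset\PSL(\CC)$ has algebraic trace.
\end{Definition}

This raises the question: \emph{which convex cocompact manifolds cover a closed one?} In particular, \emph{which hyperbolic surfaces are totally geodesic in a closed hyperbolic $3$-manifold?} Brooks \cite{Br} proved that a convex cocompact group has arbitrarily small deformations that lie in cocompact lattices. Fujii and Soma \cite{FS} proved that totally geodesic boundaries are dense in moduli space. Both arguments change the hyperbolic structure, so they say nothing about a given one. For given structures there are results under arithmeticity assumptions, such as the embedding theorems of Kolpakov, Reid and Slavich \cite{KRS}. We show that no deformation and no further assumption is needed:

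\begin{Theorem}\label{thm}
Let $N=\HH/\Lambda$ be a convex cocompact hyperbolic manifold, with $\Lambda$ non-trivial. The following are equivalent:
\begin{enumerate}
\item $N$ is algebraic.
\item $\Lambda$ is contained in a lattice of $\PSL(\CC)$.
\item For every compact subset of $N$ there is a locally isometric covering from $N$ to a closed hyperbolic manifold which is injective on that subset.
\end{enumerate}
\end{Theorem}

Brooks covers the conformal boundary with a circle packing and reflects in the circles. The last interstices can be filled only if their moduli take special values, and this forces the deformation. Nor can one hope to use an arithmetic lattice, since the traces of $\Lambda$ may be non-integral and may generate any number field.

Our construction resembles the one which Paoluzzi and Porti \cite{PP} used to prescribe isometry groups. They store the required property in one piece, and arrange that this piece is bounded by surfaces without moduli, namely totally geodesic pants. It can then be glued to the rest of the manifold with no deformation. We cannot reach pants without deforming $N$. However, by cutting along totally geodesic mirrors we can reach a \emph{finite list} of boundary surfaces, which depends only on the ring of definition of $\Lambda$. Closing up then becomes a finite system of linear equations, to be solved in positive integers, as in the work of Kahn and Markovic \cite{KM}. Because the system is finite, approximate solutions will suffice.

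Several ideas are borrowed. Neumann \cite{Ne} proposed to look for hyperbolic manifolds inside arithmetic quotients of products, and we use such a quotient throughout. Our approximate solutions combine Meyer's cut-and-project sets \cite{Me} with Bowen's method for perturbing free groups into lattices \cite{Bo}, which was applied to Cheeger constants in \cite{LLR}. The way we keep planes apart is a variant of the one in \cite{A2,BT}.

The Fuchsian and cyclic cases of the theorem give:

\begin{Corollary}\label{cor}
\begin{enumerate}
\item A closed hyperbolic surface embeds totally geodesically in a closed hyperbolic $3$-manifold if and only if $e^\ell$ is algebraic for each length $\ell$ of a closed geodesic on it.
\item A complex number $\ell$ with positive real part is the complex length of a simple closed geodesic in a closed hyperbolic $3$-manifold if and only if $e^\ell$ is algebraic.
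\end{enumerate}
\end{Corollary}

The theorem is proved in Sections~\ref{blocks} and~\ref{match}, and the corollary in Section~\ref{surfaces}. We do not treat groups with parabolic elements. We also do not know whether every surface as in the corollary is the \emph{whole} geodesic boundary of a compact manifold.

\section{Construction of the blocks}\label{blocks}

\noindent\emph{Proof of Theorem~\ref{thm}.}
Clearly (3) implies (2), which implies (1) by rigidity. Assume that $N$ is algebraic and not closed. Fix $r_0>0$ such that the given compact set lies in the $r_0$-neighbourhood of the convex core.

After conjugation, $\Lambda\subset\Gamma=\PSL(\OO)$, where $\OO$ is the ring of integers of a number field $k\subset\CC$ with one positive integer inverted. We take $k$ Galois over $\QQ$ and containing $i$ and $\sqrt[3]2$. Thus $F=k\cap\mathbf R$ has a complex place. For reduction theory and for weak and strong approximation we refer to \cite{PR}.

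The group $\Gamma$ is a lattice in $G=G_1\times G_2$. Here $G_1=\PSL(\CC)$, and $G_2$ is the product of the groups $\PSL(k_\nu)$ over the other archimedean places and the inverted primes. We identify $\gamma\in\Gamma$ with its first component and write $\gamma_2$ for the second. The group $G_2$ acts properly and cocompactly on a product $X$ of trees and of $a\ge2$ copies of $\HH$. Fix base points $o\in\HH$ and $x_0\in X$.

A point of $\HH\times X$ defines a normalized norm on $k_\nu^2$ at each of these places. For a cusp $[\xi]\in\mathbf P^1(k)$, let $\mathrm N(\xi)$ be the norm of the $\OO$-ideal generated by the coordinates of $\xi$, and put
$$h_\xi=\log \mathrm N(\xi)-\sum_\nu\log\|\xi\|_\nu-\mathrm{const}.$$
This is a combination of Busemann heights, with coefficient $1$ on each copy of $\HH$. If the constant is large, the sets $h_\xi\ge0$ are pairwise disjoint and miss $(o,x_0)$. The \emph{depth} $\delta=\max(0,\max_\xi h_\xi)$ is Lipschitz and $\Gamma$-invariant, and $\Gamma$ acts cocompactly on $\{\delta=0\}$. We write points of the upper half-space as $(p,\ell)$, with $p\in\CC$ and $\ell>0$.

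\begin{Lemma}\label{push}
There are a constant $c_0$ and a continuous $\Gamma$-equivariant map $\pi\colon\HH\times X\to X$ with the following properties.
\begin{enumerate}
\item $\delta(y,\pi(y,x))=0$, $d(x,\pi(y,x))\le\delta(y,x)$, and $\pi$ is $c_0$-Lipschitz in $y$.
\item If $f\colon\CC\to X$ is Lipschitz, then $z_f(p,\ell)=\pi((p,\ell),f(p))$ is locally $2c_0$-Lipschitz for $p$ in a bounded set and $\ell$ small enough.
\end{enumerate}
Moreover, for each neighbourhood $U$ of $1\in G_1$ there is $c_1$ such that:
\begin{enumerate}\setcounter{enumi}{2}
\item If $g\in G_1$ and $\delta(go,x)=0$, some $\gamma\in\Gamma\cap gU$ has $d(\gamma x_0,x)\le c_1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Where $h_\xi>0$, move each of the $a$ hyperbolic coordinates of $x$ a distance $\delta/a$ directly away from $\xi$. This gives (1), and along paths
$$|d\pi|\le c_0\,(|dy|+e^{\delta/2}|dx|).$$
In (2) we have $\delta\le\log(1/\ell)+O(1)$ and $|dx|=O(\ell)|dy|$, so the last term is $O(\sqrt\ell)|dy|$. Finally, $\Gamma$ is dense in $G_1$ by strong approximation. Hence (3) holds near each pair $(g,x)$ with some constant, and these pairs form a compact set modulo $\Gamma$.
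\end{proof}

By a \emph{form} we mean an indefinite Hermitian $2\times2$ matrix $v$ over $\OO$ with no isotropic vector in $k^2$. The last condition says that $q(v)=-\det v$ is not a norm from $k$ to $F$. A form defines an open disc $\{v<0\}$ in the sphere at infinity, a plane $\Pi_v$ and a half-space. Let $\langle\,,\rangle$ be the polarization of $q$. Two planes are orthogonal when $\langle v,w\rangle=0$, and have disjoint closures when $\langle v,w\rangle^2>q(v)q(w)$.

By strong approximation for $\operatorname{SU}(v)$, applied at a complex place of $F$, the stabilizer of a disc in $\Gamma$ is dense in its stabilizer in $G_1$. The reflection in $\Pi_v$ is semilinear over $k$, so it also acts isometrically on $X$. Let $X_v$ be its fixed set. As $X$ is CAT(0), the set $X_v$ is convex and non-empty, and $X_v\cap X_w\ne\emptyset$ if $v\perp w$.

\begin{Lemma}\label{planes}
Let $v$ range over finitely many $\Gamma$-orbits of forms. The sets $\Pi_v\times X_v$ form a locally finite family, and $\delta$ is bounded on their union.
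\end{Lemma}

\begin{proof}
If $\Pi_v\times X_v$ meets a given bounded set, the reflection is bounded at each of our places. So is $v$, because $\det v$ takes finitely many values. Since $\OO$ is discrete in the product of these places, there are finitely many such $v$.

The same bound, translated by $G$, gives $\prod_\nu|v(\xi)|_\nu\le C\prod_\nu\|\xi\|_\nu^2$ at every point of $\Pi_v\times X_v$. As $v(\xi)\ne0$, the left side is at least $\mathrm N(\xi)^2$ by the product formula. This bounds $h_\xi$ from above.
\end{proof}

We now choose the forms to be used. The discs of radius $1/(4\sqrt2)$ centred at the points of $\frac14\ZZ$ are a \emph{chain}: consecutive ones are orthogonal, and the others have disjoint closures. Take a form $v_0$. We may assume that the coordinate $z$ on the sphere was chosen so that the disc of $v_0$ is the one centred at $0$, and $o=(0,1)$. Let $\tau(z)=z+1$. Fix once and for all a small symmetric neighbourhood $U$ of $1\in G_1$, with its constant $c_1$. The set
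$$E=\{\gamma\in\Gamma\cap U\tau U^2:\ d(\gamma x_0,x_0)\le2c_1+6c_0\}$$
is finite. For each $\gamma\in E$ choose a chain of forms
$$v_0,\ u,\ w,\ u',\ \gamma v_0$$
whose discs are close to those centred at $0,\frac14,\frac12,\frac34,1$. We call it the \emph{link} of $\gamma$.

Links exist by weak approximation. Indeed, the triples $(u,w,u')$ satisfying the orthogonality relations form a vector bundle over a Zariski open set of $w$'s. At three different large primes of $F$ inert in $k$, we may require $q(u)$, $q(w)$ and $q(u')$, respectively, to have odd valuation. We then clear denominators.

Let $\V$ be the union of the $\Gamma$-orbits of all these forms and their negatives. Colour the orbits of $\pm v_0,\pm w$ black and those of $\pm u,\pm u'$ white. After rescaling $u$ and $u'$, no form has both colours.

\begin{Definition}
A \emph{pattern} is a subset of $\V$ in which any two discs either have disjoint closures, or are orthogonal and of different colours. It bounds a right-angled polyhedron $P$, the complement of its half-spaces, with reflection group $W$. A \emph{block} is a pattern together with a torsion-free group $H\subset\Gamma$ preserving it, such that $W\rtimes H$ is discrete and convex cocompact.
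\end{Definition}

Let $\hat P$ be the closure of $P$ in the closed ball, minus the limit set of $H$. The compact manifold $\hat P/H$ underlies the Kleinian orbifold of $W\rtimes H$. The \emph{faces} of the block are the components of the part of $\hat P$ at infinity, counted modulo $H$. We regard a face as carrying its stabilizer and the forms along its sides. A \emph{gap} is a face which is a compact disc. A finite pattern is a block with $H$ trivial.

To \emph{refine} a face is to add finitely many $H$-orbits of discs, so that we still have a pattern. Each new closed disc must lie in the interior of the face, or else meet exactly one old closed disc and have its remaining part in the face. In the second case the new disc is symmetric in the old circle. It follows that a refinement of a face can be used in any block having that face, independently of what is done in the other faces. The result is again a block.

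\begin{Lemma}\label{arcs}
Let $\alpha$ be a smooth properly embedded arc in a face, orthogonal to the sides and missing the corners. Every neighbourhood of $\alpha$ contains a chain which runs along $\alpha$, joins the two discs at its ends, and can be added to the pattern.
\end{Lemma}

\begin{proof}
We may assume that $\alpha\subset\CC$ and that it is straight near its ends. Let $\lambda>0$ be small. The form at an end of $\alpha$ is joined to $\Gamma v_0$ by between one and four orthogonality relations in $\V$, with alternating colours. Using the density of the successive stabilizers, we move these forms as close as we like to a chain of discs of radius $\lambda/(4\sqrt2)$ centred on $\alpha$. We do this at both ends.

Join the centres of the two last discs by points $p_0,\dots,p_n$ along $\alpha$. We take the steps $|p_{i+1}-p_i|$ at most $\lambda$, equal to $\lambda$ at both ends, and with consecutive ratios close to $1$. Put $g_i(z)=p_i+(p_{i+1}-p_i)z$ and $g_n=g_{n-1}\tau$. Then $g_i^{-1}g_{i+1}\in\tau U$. By density of the stabilizer of $v_0$, the two last forms are $\gamma_0v_0$ and $\gamma_nv_0$, with $\gamma_0\in g_0U$ and $\gamma_n\in g_nU$. These two elements do not depend on the intermediate points.

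Choose a Lipschitz map $f$ equal to $\gamma_0x_0$ and $\gamma_nx_0$ on neighbourhoods of the two ends, fixed before $\lambda$. Inside these neighbourhoods let the steps decrease geometrically, until they are small enough for Lemma~\ref{push}(2). The points $z_i=z_f(g_io)$ then satisfy $d(z_i,z_{i+1})\le4c_0$. Also $z_0$ and $z_n$ are within $c_0$ of $\gamma_0x_0$ and $\gamma_nx_0$.

For $0<i<n$, apply Lemma~\ref{push}(3) to $(g_i,z_i)$ to get $\gamma_i$. Then $\gamma_i^{-1}\gamma_{i+1}\in E$ for all $i$, and we insert the $\gamma_i$-translate of its link. Locally the resulting discs are close to a similar copy of the model chain. So they form a chain along $\alpha$.
\end{proof}

In particular every face can be refined into gaps: add a small disc if it has no sides, and cut along arcs. We need a uniform version of this. Put $\Delta=\{|z|<\frac14\}$ and $\Delta'=\{|z|\le\frac12\}$. As $U$ is small, $0\in g\Delta$ and $g\Delta'\subset\{|z|<\frac34\}$ for $g\in U$. A \emph{$t$-atlas} for a block is a finite union $S\subset\Gamma$ of $H$-orbits such that, for $\gamma,\gamma'\in S$:
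\begin{itemize}
\item $\gamma\Delta$ meets a face, and $\gamma\Delta'$ misses the limit set of $H$ and its own other $H$-translates;
\item if $\gamma\Delta'$ meets $\gamma'\Delta'$, then $\gamma(o,x_0)$ and $\gamma'(o,x_0)$ are within distance $t$;
\item if the circle of a form $v$ of the pattern meets $\gamma\Delta'$, then $\Pi_v\times X_v$ is within distance $t$ of $\gamma(o,x_0)$.
\end{itemize}

\begin{Lemma}\label{atlas}
For each $t$ there is a finite list of gaps in the interior of $\Delta'$ with the following property. Given a $t$-atlas $S$, the faces covered by $S\Delta$ can be refined into gaps $\gamma R$, with $\gamma\in S$ and $R$ in the list. Each new disc lies in some $\gamma\Delta'$.
\end{Lemma}

\begin{proof}
Each $\gamma\Delta'$ meets boundedly many others. So $S$ splits into a bounded number of $H$-invariant classes, in each of which these discs are disjoint. We treat the classes in turn.

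For $\gamma$ in the current class, take the discs of the current pattern that meet $\gamma\Delta'$, and translate them by $\gamma^{-1}$. Choose a generic curve around the annulus $\Delta'\setminus\Delta$, crossing the circles orthogonally. Add a small disc on it if it meets none. Replace its uncovered arcs by chains inside the annulus, using Lemma~\ref{arcs}. Now translate back by $\gamma$.

We make these choices once for each translated configuration, so the construction is $H$-equivariant. By Lemma~\ref{planes}, only finitely many configurations can occur in the first round. By induction and the second condition on an atlas, the same holds in every round. These finite sets depend only on $t$. At the end, a face meeting $\gamma\Delta$ lies in the interior of $\gamma\Delta'$, and has one of finitely many shapes there. We cut each shape into gaps in a fixed way.
\end{proof}

\begin{Lemma}\label{list}
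There is a finite set $\B$ of $\Gamma$-orbits of gaps such that every face can be refined, by arbitrarily small discs, into gaps of $\B$.
\end{Lemma}

\begin{proof}
It suffices to treat a gap $R$, in the finite pattern formed by its sides. Translating by $\Gamma$, assume $R\subset\CC$. Choose a Lipschitz map $f\colon\CC\to X$ which sends each side into the corresponding $X_v$. To do so, send the corners into the sets $X_v\cap X_w$, extend along the sides by convexity, and then extend over the plane.

For small $\lambda$ and $p\in R$, apply Lemma~\ref{push}(3) to the map $z\mapsto p+\lambda z$ and the point $z_f(p,\lambda)$, obtaining $\gamma_p$. Finitely many discs $\gamma_p\Delta$ cover $R$. We claim that they give a $t$-atlas, with $t$ independent of $R$ and $\lambda$.

If $\gamma_p\Delta'$ meets $\gamma_{p'}\Delta'$, then $|p-p'|\le2\lambda$, and Lemma~\ref{push}(2) gives the second condition. If the circle of $v$ meets $\gamma_p\Delta'$, then a side of $R$ on that circle has a point $p'$ within $3\lambda$ of $p$. The point $(p',\lambda)$ is within distance $1$ of $\Pi_v$, and $f(p')\in X_v$. By Lemma~\ref{planes} the depth of this pair is bounded. So $z_f(p',\lambda)$ is at bounded distance from $X_v$, which gives the third condition. Now apply Lemma~\ref{atlas}.
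\end{proof}

A block is \emph{standard} if all its faces belong to $\B$. Gaps bounded by only one or two discs occur only in patterns with at most two discs, so we discard them from $\B$. The group of a standard block $B$ is then infinite. Let $C(B)$ be the closed $r_0$-neighbourhood of its convex core. This is a compact hyperbolic orbifold with black and white mirrors, and it has one boundary component for each gap.

\emph{The boundary component facing a gap $R$ depends only on $R$.} Indeed, the component of the domain of discontinuity containing $R$ is the orbit of $R$ under the group generated by the reflections in its sides, and that group is its stabilizer. The part of the convex hull boundary facing this component is the boundary of the hull of its complement. These finitely many surfaces play the role of the pants in \cite{PP}.

\section{Showing that the boundaries can be matched}\label{match}

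For each $\Gamma$-orbit of faces fix a refinement as in Lemma~\ref{list}, the trivial one for the elements of $\B$. For any block $B$, let $\partial B\in\ZZ^\B$ count the resulting gaps. Let $L\subset\QQ^\B$ be the span of the vectors $\partial T$, where $T$ is a finite pattern. It is spanned by the standard ones.

\begin{Lemma}\label{span}
We have $\partial B\in L$ for every block $B$.
\end{Lemma}

\begin{proof}
We may assume that $B$ is standard and has at least one face. The manifold $\hat P/H$ is homeomorphic to a compact core of $\HH/H$, so it depends only on $H$ \cite{MMS}. It has a hierarchy by incompressible surfaces with non-empty boundary \cite[Theorem 1.2]{Wa}. If it is a ball, then $B$ is a finite pattern. Otherwise let $\Sigma$ be the first surface. Since gaps are discs, we may isotope $\Sigma$ off them.

Let $J$ be a lift to $\hat P$ of $\Sigma$, or of one of the compact pieces obtained by cutting along $\Sigma$. Let $B_J$ consist of the forms whose walls meet $J$, together with the stabilizer of $J$ in $H$, and let $P_J$ be its polyhedron. This is a block. Indeed, by a theorem of Thurston \cite[Proposition 7.1]{Mo}, finitely generated subgroups of a convex cocompact group of infinite covolume are convex cocompact.

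Let $J$ be a lifted piece and $\Sigma'$ a lift of $\Sigma$ in its frontier. Then $\Sigma'$ is properly embedded in both $\hat P_J$ and $\hat P_{\Sigma'}$, and separates them. We claim that the sides opposite to $J$ coincide. Consider a closed half-space of $B_J$ which does not belong to $B_{\Sigma'}$. It meets $\hat P_{\Sigma'}$ in a connected set, which meets $J$ and misses $\Sigma'$. So it misses the opposite side. The limit set of the stabilizer of $J$ misses that side too, since it lies in the closure of $J$. This proves the claim.

Thus the faces of $B_J$ are the gaps in $J$ together with, for each such $\Sigma'$, the faces of $B_{\Sigma'}$ on the side opposite to $J$. Summing over the one or two pieces, each side of $\Sigma$ occurs once. Hence
$$\partial B=\sum_J\partial B_J-\partial B_{\Sigma'}.$$
If $H$ is free, we cut along discs. Then $B_{\Sigma'}$ is a finite pattern, and we conclude by induction on the rank. In general $\pi_1\Sigma$ is free, and we conclude by induction on the length of the hierarchy.
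\end{proof}

It remains to produce the vectors $-\partial T$, at least approximately. We shall place many copies of $C(T)$ in an orbifold with few boundary components, and remove them. The room for these copies comes from the next lemma.

\begin{Lemma}\label{free}
For all $\rho>2$ and $\eta>0$ there are a finitely generated free discrete group $H_0\subset G_1$ and an $H_0$-invariant closed convex set $Y\subset\HH$ such that:
\begin{enumerate}
\item $Y/H_0$ is compact, with smooth strictly convex boundary;
\item non-trivial elements of $H_0$ move every point by more than $\rho$;
\item $\partial Y/H_0$ is covered by at most $\eta\vol(Y/H_0)$ unit balls.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take a closed fibred hyperbolic manifold with injectivity radius greater than $\rho$, and let $\Phi$ be the group of the fibre. Choose an epimorphism $\Phi\to\ZZ$, with kernel $\Phi_0$. Write $\Phi=\langle s,A\rangle$, with $A\subset\Phi_0$ finite. The groups
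$$H_n=\langle s^iAs^{-i}:|i|\le n\rangle\qquad(n\ge1)$$
exhaust $\Phi_0$. They are free of rank $O(n)$, and convex cocompact by \cite{SS}.

The limit set of $\Phi_0$ is the whole sphere, so the convex hulls of the $H_n$ exhaust $\HH$. Given $b$, choose $b$ unit balls which embed disjointly in $\HH/\Phi$. They lie in the hull of some $H_j$. Their translates by $s^i$, for $|i|\le n-j$, lie in the hull of $H_n$ and are disjoint modulo $\Phi_0$. So the volume of the convex core of $H_n$, divided by $n$, tends to infinity.

We claim that the boundary of this core is covered by $O(n)$ unit balls. It is intrinsically a hyperbolic surface of area $O(n)$, which takes care of the points of intrinsic injectivity radius at least $1$. Through any other point there is an essential simple loop of length less than $2$. It lifts to a loop on the boundary of the hull which separates the limit set.

Now consider the $H_n$-orbit of the segments $[s^io,s^{i+1}o]$ and $[s^io,s^i\alpha o]$, for $|i|\le n$ and $\alpha\in A$, and project it to the hull. This graph is connected, has length $O(n)$ modulo $H_n$, and accumulates on the whole limit set. So it meets the geodesic cone on our loop, and passes within distance $1$ of our point. This proves the claim.

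Take $H_0=H_n$ with $n$ large. For $Y$, take a smooth strictly convex invariant neighbourhood of the hull, contained in its $1$-neighbourhood.
\end{proof}

\begin{Proposition}\label{bulk}
Let $T$ be a finite standard pattern and $\varepsilon>0$. For some $n>0$ there is a finite family of standard blocks $B$, with at most $\varepsilon n$ gaps in all, such that the interiors of the orbifolds $C(B)$ contain $n$ disjoint copies of $C(T)$, embedded by elements of $\Gamma$.
\end{Proposition}

\begin{proof}
Let $K$ be the compact subset of the polyhedron of $T$ which represents $C(T)$. Add many pairs of tiny disjoint discs in the gaps of $T$, with half-spaces missing $K$. The limit set of the resulting pattern $T^+$ can be made as dense in the sphere as we like. So we may assume that its hull contains $K$. Choose $r$ such that the open ball $B(o,r)$ contains $K$ and meets every wall of $T^+$.

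\medskip\noindent\emph{Arrangements of planes.}
There is a relatively compact open neighbourhood $U_2$ of $1\in G_2$ such that, if $\gamma_2\in U_2^{-1}U_2$ and $v,w\in T^+$, then:
\begin{itemize}
\item[(a)] $\langle v,\gamma w\rangle=\langle v,w\rangle$, or $\langle v,\gamma w\rangle^2>q(v)q(w)$;
\item[(b)] $\gamma w=w$, or $\Pi_{\gamma w}$ misses $B(o,r)$;
\item[(c)] $\gamma=1$, or $d(o,\gamma o)>2r$.
\end{itemize}
All three follow from discreteness: a non-zero element of $\frac12\OO$ which is small at our other places is large in $\CC$.

The \emph{model} of $g=(g_1,g_2)\in G$ consists of
$$Z(g)=\{\gamma\in\Gamma:\gamma_2\in g_2U_2\},\qquad \A(g)=Z(g)\,T^+,\qquad z_g(y)=\pi(y,g_2x_0).$$
It depends only on $g_2$, and $\Gamma$-equivariantly. By (a), distinct planes of $\A(g)$ have disjoint closures, or are orthogonal and of different colours. (When $v=w$, equality in (a) forces $\gamma v=v$, since otherwise the circles would be tangent at a point of $\mathbf P^1(k)$.)

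If $v\in\A(g)$, then $g_2x_0$ is at bounded distance from $X_v$. So Lemmas~\ref{planes} and~\ref{push} give a constant $t_0$, depending only on $T^+$ and $U_2$, with
\begin{equation}\label{near}
\delta(y,g_2x_0)\le t_0,\qquad d(z_g(y),X_v)\le t_0\qquad(v\in\A(g),\ y\in\Pi_v).
\end{equation}

\medskip\noindent\emph{Making the models periodic.}
This step follows \cite{Bo}. Take $H_0$ and $Y$ from Lemma~\ref{free}, with $\rho$ a large absolute constant and $\eta$ small. Put $V=\vol(Y/H_0)$. As $\eta$ is small, there is a compact set $Q\subset Y$ of volume at least $V/2$, at distance more than $r+1$ from $\partial Y$, whose $H_0$-translates are disjoint. Call $\gamma\in Z(g)$ \emph{marked} if $\gamma o\in g_1Q$. By unfolding, the mean number of marked elements over $\Gamma\backslash G$ is $\kappa\vol Q$, where $\kappa>0$ depends only on $U_2$.

Choose a Borel fundamental domain $\D\subset G$ for $\Gamma$ on which $(g_1o,z_g(g_1o))$ is bounded. For $g\in\D$ and $s$ in a basis of $H_0$, define $\beta(g,s)\in\Gamma$ by $gs\in\beta(g,s)\D$. This takes finitely many values, since $z_g$ is $c_0$-Lipschitz.

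Fix a very large ball about $o$. If a plane of $\A(g)$ or a point of $Z(g)o$ meets it, then $g_2$ is bounded, by (\ref{near}) and Lemma~\ref{push}(1). So only finitely many forms and elements occur in this way. Hence we can partition $\D$ into finitely many Borel \emph{cells}, on each of which:
\begin{itemize}
\item the $\beta(g,s)$, the marked elements, and the parts of $Z(g)$ and $\A(g)$ meeting the ball are constant;
\item $g_1$ and the restriction of $z_g$ to the ball vary as little as we wish.
\end{itemize}
The last point uses the Arzel\`a--Ascoli theorem. The radius of the ball and the precision are chosen after $H_0$, $Y$ and $Q$.

Let $\mu(e)$ be the normalized Haar measure of a cell $e$. Let $\mu(e,s,e')$ be that of the set of $g\in e$ with $gs\in\Gamma e'$. By invariance,
$$\sum_{e'}\mu(e,s,e')=\mu(e)=\sum_{e'}\mu(e',s,e).$$
These equations have a nearby rational solution with the same support. Clear denominators, and take the resulting number of points labelled by each cell. For each $s$, choose a permutation of these points with the resulting numbers of transitions. We get a right action of $H_0$ on a finite set. On some orbit $H'\backslash H_0$, of size $m$ say, the mean number of marked elements is at least $\kappa V/4$.

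Write $e(h)$ for the label of $H'h$, and choose a point $g_e$ in each cell. Define
$$\beta(1)=1,\qquad\beta(hs)=\beta(h)\,\beta(g_{e(h)},s),\qquad\psi(h)=\beta(h)\,g_{e(h)}\in G.$$
Then $\beta$ is a homomorphism on $H'$, and $\psi$ is equivariant for it. Each transition that we used has positive measure. So for all $h$ and $s$ there is $g\in\beta(h)e(h)$ with $gs\in\beta(hs)e(hs)$. Since $g$ and $gs$ have the same model, the models of $\psi(h)$ and $\psi(hs)$ agree on a very large ball about $\psi_1(h)o$. Here agreement is exact for $Z$ and $\A$, and up to a small error for $z$. Also $\psi_1(h)^{-1}\psi_1(hs)$ is very close to $s$.

Average the maps $y\mapsto\psi_1(h)h^{-1}y$ in the hyperboloid model, using a fixed smooth $H_0$-equivariant partition of unity on $Y$ with compact supports. We obtain an equivariant map $\varphi\colon Y\to\HH$ which is locally $C^2$-close to an isometry. It induces a hyperbolic metric with convex boundary on $Y/H'$. Therefore $\varphi$ embeds $Y$ onto a closed convex set $Y'$, and $H=\beta(H')\subset\Gamma$ is free and convex cocompact \cite[I.1.4]{CEG}.

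To a point $\varphi(y)$ we attach the models of those $\psi(h)$ which enter the average at $y$. Put $r'=2r+\rho+10$. By our choices, the models attached to two points of $Y'$ within distance $r'$ agree on the $r'$-ball about either of them, with error at most $1$ for $z$.

\medskip\noindent\emph{Cutting into blocks.}
Let $\A$ be the set of forms whose plane contains a point of $Y'$ and which belong to a model attached to that point. If such a plane passes within $\rho$ of a point $y\in Y'$, its form belongs to the models at $y$. Indeed, the segment between the two points lies in $Y'$ and stays within $\rho$ of the plane, so membership propagates along it.

Next, suppose that a plane meets $Y'$ and that its closure contains a point outside the limit set of $H$. Then the plane passes within distance $1$ of the nearest point projection of that point to $Y'$, because the triangle involved has angle at least $\pi/2$ at the projection. If instead its closure contains a limit point, the plane is asymptotic to a ray in $Y'$. It follows that two planes of $\A$ whose closures meet belong to a common model. So they are orthogonal and of different colours. It also follows that $\A$ is locally finite in the closed ball minus the limit set.

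The group $H$ acts cocompactly on this last space. Hence $\A$ cuts $\HH$ into finitely many $H$-orbits of right-angled polyhedra, and each of them, with its stabilizer, is a block. These blocks form our family.

If $\gamma$ is marked for $\psi(h)$, then $\gamma o$ is very close to $\varphi(hQ)$. So different $h$ give different elements, and there are at least $\kappa mV/4$ orbits of marked elements under $H$. The balls $\gamma B(o,r)$ lie in $Y'$, and are disjoint by (c). By (b), the forms of $\A$ whose planes meet such a ball are exactly those of $\gamma T^+$. Thus $\gamma K$ lies in a polyhedron whose pattern contains $\gamma T^+$, and in the convex hull for that block. This gives at least $\kappa mV/4$ disjoint copies of $C(T)$. They survive any refinement whose half-spaces miss $Y'$.

\medskip\noindent\emph{Counting the gaps.}
Consider those $g\in G_1$ with $go\in\partial Y'$ which send the half-space over the unit disc to the outer supporting half-space at $go$. The points $g(0)$ fill the domain of discontinuity of $H$. The disc $g\{|z|\le\frac34\}$ projects to $Y'$ within an absolute distance of $go$, and we take $\rho$ much larger than this distance.

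Let $S$ consist of all $\gamma\in\Gamma\cap gU$ with $d(\gamma x_0,z(go))\le c_1$. Here $g$ is as above and $z$ belongs to a model at $go$. This set is $H$-invariant, and $S\Delta$ covers the domain of discontinuity by Lemma~\ref{push}(3). As $z$ is Lipschitz, each unit ball contributes boundedly many elements. So $|S/H|\le c\,\eta mV$, with $c$ independent of $\eta$.

If two discs $\gamma\Delta'$ meet, the corresponding points $go$ are at bounded distance, and so are the points $\gamma x_0$. By the choice of $\rho$, the two elements cannot differ by a non-trivial element of $H$. If a circle of $\A$ meets $\gamma\Delta'$, its plane passes near $go$, and (\ref{near}) applies. So for each block, the $\gamma\in S$ such that $\gamma\Delta$ meets one of its faces form a $t$-atlas, with $t$ independent of $\eta$. By Lemma~\ref{planes}, each $\gamma\Delta$ meets boundedly many circles, and is therefore used by boundedly many polyhedra.

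Apply Lemma~\ref{atlas}. Then refine each gap of its finite list into gaps of $\B$, in a fixed way and inside $\Delta'$. The new half-spaces miss $Y'$. The blocks are now standard, and have at most $c'\eta mV$ gaps, with $c'$ independent of $\eta$. It suffices to take $\eta<\varepsilon\kappa/(4c')$.
\end{proof}

We can now close up. The empty pattern with the group $\Lambda$ is a block. Refine it to a standard block $B_0$, with half-spaces missing the $r_0$-neighbourhood of the hull of $\Lambda$. Then $C(B_0)$ contains the $r_0$-neighbourhood of the convex core of $N$, away from the mirrors.

Choose finite standard patterns $T_1,\dots,T_d$ whose boundaries span $L$, and a small rational $\varepsilon>0$. Apply Proposition~\ref{bulk} to each $T_j$. Let $n_j$ be the number of copies obtained, and let $b_j\in\ZZ^\B$ count the gaps of the family. By Lemma~\ref{span}, the vector $\varepsilon\,\partial B_0+\sum_j b_j/n_j$ belongs to $L$, and it tends to $0$ with $\varepsilon$. So for small $\varepsilon$ it equals $\sum_j a_j\partial T_j$, with rational $|a_j|<1$. In other words,
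$$\varepsilon\,\partial B_0+\sum_j(1-a_j)\,\partial T_j+\sum_j\frac1{n_j}\,(b_j-n_j\,\partial T_j)=0.$$

Let $N_j$ be the union of the orbifolds $C(B)$ of the $j$-th family, with the interiors of the $n_j$ copies of $C(T_j)$ removed. Its convex boundary components are counted by $b_j$, and its concave ones by $n_j\partial T_j$. Clear denominators in the equation, and take the resulting positive numbers of copies of $C(B_0)$, $C(T_j)$ and $N_j$. For each element of $\B$ there are as many convex as concave boundary components. Glue them in pairs by elements of $\Gamma$. Paired pieces lie on opposite sides of the same surface, so their hyperbolic structures fit together unchanged.

We obtain a closed hyperbolic orbifold with oriented underlying space. Its singular set consists of black and white mirrors, and mirrors meet only if their colours differ. Double it along the black mirrors, and then along the white ones. The result is a closed orientable hyperbolic manifold. One of its components $M$ contains an isometric copy of the $r_0$-neighbourhood of the convex core of $N$. Hence $\Lambda\subset\pi_1M$ after conjugation, and the covering $N\to M$ is injective on that neighbourhood. Theorem~\ref{thm} is proved.\qed

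\section{Prescribing surfaces and geodesics}\label{surfaces}

\noindent\emph{Proof of Corollary~\ref{cor}.}
An element of complex length $\ell$ has trace $\pm2\cosh(\ell/2)$, which is algebraic exactly when $e^\ell$ is. So both conditions are necessary.

Conversely, apply Theorem~\ref{thm} to the Fuchsian group of the surface, or to the cyclic group generated by $z\mapsto e^\ell z$. The convex core is the surface in the first case, and a closed geodesic of complex length $\ell$ in the second. By (3), it embeds in a closed hyperbolic manifold.\qed

\end{document}
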